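\documentclass{amsart}

\title{Invariant ideals of small degree are realized by finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\map}{map}
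\DeclareMathOperator{\Real}{Re}

\begin{document}

\begin{abstract}
We show that $BP_*/J$ is the Brown-Peterson homology of a finite spectrum whenever $J$ is an invariant ideal generated by polynomials of degree at most $c_np$ in $v_1,\ldots,v_n$, where $c_n>0$ depends only on $n$. The statement fails in degree $p$. This extends the recent construction of Smith-Toda complexes at large primes from prime ideals to all invariant ideals in this range. We prove similar results for comodules generated by primitives and for modules over the Steenrod algebra.
\end{abstract}

\maketitle

\section{Introduction}
After fifty years, there are new Smith-Toda complexes. For every $n$, OpenAI \cite{OAI:Vn} constructs a prime $p$ and a finite spectrum $V(n)$ with $BP_*V(n)=BP_*/I_{n+1}$, where $I_{k}=(p,v_1,\ldots,v_{k-1})$. Angeltveit \cite{An26}, improving on \cite{OAI:V4}, constructs $V(4)$ at every prime $p\geq 11$.

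These complexes answer the first case of a question that goes back to Smith \cite{Sm70}: for which ideals $J$ is $BP_*/J$ the $BP$-homology of a finite spectrum? Such an ideal has to be finitely generated and invariant, and the $I_k$ are the prime ones. The usual method is to cone off one self map at a time. That only produces ideals generated by regular sequences, so it already misses $I_k^2$. We show that invariance is the only condition, up to a degree which grows linearly with $p$.

\begin{theorem}\label{t:main}
For every $n\geq 1$ there is a number $p_0(n)$ with the following property. Let $d\geq 1$ and let $p$ be a prime with
\begin{equation}\label{eq:range}
 p\geq p_0(n)\qquad\text{and}\qquad p>2^n(d+1).
\end{equation}
Let $J\subset BP_*$ be a homogeneous ideal generated by polynomials of degree at most $d$ in $v_1,\ldots,v_n$ with coefficients in $\Zp$. Then the following are equivalent.
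\begin{enumerate}
\item There is a finite $p$-local spectrum $X$ with $BP_*X\cong BP_*/J$.
\item The ideal $J$ is invariant.
\item The ideal $J$ is a sum of products of the ideals $I_1,\ldots,I_{n+1}$.
\end{enumerate}
If these hold and $p>3\cdot 2^n(d+1)$, then $X$ can be chosen to be a homotopy associative and homotopy commutative ring spectrum.
\end{theorem}

Powers of $p$ do not count towards the degree. For example, $BP_*/I_{n+1}^k$ is realized for all $k<2^{-n}p-1$ once $p\geq p_0(n)$. The theorem also decides, for any fixed set of monomials in $p,v_1,v_2,\ldots$, whether the quotient is realized at large primes.

For $n\geq 2$ the linear growth in $p$ is best possible. The ideal $(p,v_1^p,v_2^p)$ is invariant, but it is not realized at any odd prime because of Toda's differential on $\beta_{p/p}$ \cite[Section 6.4]{Ra04}.

The method is not limited to cyclic modules.

\begin{theorem}\label{t:primitive}
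Assume \eqref{eq:range}. Let $M$ be a $BP_*BP$-comodule with $I_{n+1}^dM=0$. Suppose $M$ is generated by finitely many primitives, subject to relations with coefficients in $\Zp[v_1,\ldots,v_n]$. Then $M\cong BP_*X$ as comodules for some finite spectrum $X$.
\end{theorem}

\begin{theorem}\label{t:steenrod}
Assume \eqref{eq:range}. Let $M$ be a finite module over the mod $p$ Steenrod algebra whose top and bottom degrees differ by less than $2(p-1)p^n$. Suppose that every product of $d$ reduced powers of positive degree acts trivially on $M$, as it does if $\dim M\leq d$. Then $H^*V(n)\otimes M$ is the cohomology of a finite spectrum.
\end{theorem}

So one tensor factor removes the obstructions to realizing all of these modules at once, including the obstructions of Hopf invariant one type.

Earlier realizations of cyclic modules include those of Smith \cite{Sm70}, Toda \cite{To71} and Oka \cite{Ok77} at low heights, and the generalized Moore spectra of Hopkins and Smith \cite{HS98}, whose exponents cannot be prescribed. After chromatic localization at a large prime there are general algebraicity theorems \cite{BSS20,Ps21}, but they do not produce finite spectra.

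We claim no credit for the case $J=I_{n+1}$. The construction in \cite{OAI:Vn} works for an arbitrary nonprincipal ultrafilter, so it gives $V(n)$ at all large primes, and it is an input to our proof. This is where $p_0(n)$ comes from, and we obtain no bound on it for $n\geq 5$. For $n\leq 4$, Angeltveit's theorem lets us drop the condition $p\geq p_0(n)$ (Remark \ref{r:explicit}).

\subsection{Proof strategy}
The $p$-local sphere agrees with $H\Zp$ through degree $2p-4$. We use this to build a graded $E_\infty$-algebra $A$ over $\Zp$ out of \emph{all} the stable stems, in such a way that any $A$-module with cells in degrees $0$ to $2p-4$ determines a finite spectrum.

Next we record the Smith-Toda complexes as a map $R\to A$, where $R$ is the commutative differential graded algebra which carries the universal iterated Koszul complex. Universal coefficient algebras of this kind are used in \cite{OAI:Vn}. We regrade $R$ so that it becomes connective, by placing $v_j$ in the degree it would have at the prime $2$. This accounts for the factor $2^n$.

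The main point is that $R$ has many more modules than Koszul complexes. Every $\Zp[v_1,\ldots,v_n]$-module with a flat connection along the vector fields $v_i\,\partial/\partial v_j$, $i<j$, has a de Rham complex which is an $R$-module. Base change to $A$ then gives a finite spectrum with the expected $BP$-homology (Theorem \ref{t:functor}). Finally, in degrees less than $p$, an ideal is invariant exactly when it is preserved by these vector fields.

\subsection{AI assistance}
This paper was written by Claude, an AI model made by Anthropic. It has not been checked by a human referee.

\section{Background}
Throughout, $p$ is odd, spectra are $p$-local, $q=2p-2$ and $c=2p-4$. We use Araki's generators $v_j$, with $v_0=p$, and regard them as elements of $MU_*$ by Quillen's splitting. We write $O=\Zp[v_1,\ldots,v_n]$ and $I=I_{n+1}$, and we use the same names for the ideals $I_k$ in $O$ and in $BP_*$. By a monomial we mean a product $v_0^{\alpha_0}\cdots v_n^{\alpha_n}$.

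\begin{lemma}\label{l:etaR}
Let $u=v_0^{\alpha_0}\cdots v_n^{\alpha_n}$ with $\alpha_k<p$ for $k\geq 1$, and put $|\alpha|=\alpha_0+\cdots+\alpha_n$. For $1\leq j\leq n$, the coefficient of $t_1^{p^{j-1}}$ in $\eta_R(u)$ is congruent to $v_{j-1}\,\partial u/\partial v_j$ modulo $I^{|\alpha|+p-1}$.
\end{lemma}

\begin{proof}
We have $\sum^F t_i\,\eta_R(v_j)^{p^i}=\sum^F v_i\,t_j^{p^i}$ \cite[Section A2.2]{Ra04}. All the terms lie in the ideal generated by $p,v_1,v_2,\ldots$, and $F(x,y)\equiv x+y$ modulo $(x,y)^p$ for degree reasons. Taking the component in degree $|v_k|$, $k\leq n$, gives
\[
 \eta_R(v_k)\equiv\sum_{i=0}^k v_i\,t_{k-i}^{p^i}\pmod{I^p}.
\]
Now multiply out. Choosing the term $v_{k-1}t_1^{p^{k-1}}$ from $\beta_k$ of the factors $v_k$ produces $t_1$ to the power $\sum\beta_kp^{k-1}$. Since $\beta_k<p$, this exponent is $p^{j-1}$ only when $\beta_j=1$ and the other $\beta_k$ vanish.
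\end{proof}

We will use an elementary version of Pstr\k{a}gowski's synthetic spectra \cite{Ps23}. The idea of truncating the unit to get an algebraic category is familiar from \cite{Ps21}.

Let $\cS$ be the $\infty$-category of additive presheaves of spectra on the $\infty$-category of finite wedges of even spheres. It is symmetric monoidal under Day convolution, compatibly with the pointwise $t$-structure. It is compactly generated by the invertible objects $S(w)=\tau_{\geq0}\map(-,S^{2w})$, and we write
\[
 \pi_{i,w}F=[\Sigma^iS(w),F]=\pi_iF(S^{2w}).
\]
We call $i$ the \emph{homological degree} and $w$ the \emph{weight}. There is a colimit preserving symmetric monoidal functor $\Real$ from $\cS$ to spectra with $\Real S(w)=S^{2w}$. Its right adjoint is $E\mapsto\map(-,E)$.

For an $E_\infty$-ring $E$ let $A_E=\tau_{\leq c}\tau_{\geq0}\map(-,E)$. This is a commutative algebra in $\cS$ with $\pi_{i,w}A_E=\pi_{2w+i}E$ for $0\leq i\leq c$. Put $A=A_{S^0}=\tau_{\leq c}S(0)$.

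The endomorphism ring of the unit in $A$-modules is $\tau_{\leq c}S^0=H\Zp$. In particular the invertible modules $A\otimes S(w)$ span an ordinary groupoid, and the degree one maps $S^{2w}\wedge S^{2w'}\to S^{2w+2w'}$ make $w\mapsto A\otimes S(w)$ a symmetric monoidal functor on $\bZ$. We get a symmetric monoidal left adjoint from weight graded complexes of $\Zp$-modules to $A$-modules, which takes a set of invertible compact generators to another. By Morita theory \cite[Proposition 5.29]{MNN17} we may therefore treat $A$ and $A_E$ as weight graded $E_\infty$-algebras over $\Zp$, with the same symmetric monoidal categories of modules. All our complexes and commutative differential graded algebras (cdgas) carry such a weight grading, which contributes no signs.

We say that an object of $\cS$ \emph{has cells in $[0,a]$} if it has a filtration whose $k$th quotient, for $0\leq k\leq a$, is a finite sum of objects $\Sigma^kS(w)$. We use the same words for modules over $A$ or over a cdga.

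\begin{lemma}\label{l:lift}
The functor $F\mapsto A\otimes F$ is an equivalence between the homotopy categories of objects of $\cS$ and of $A$-modules with cells in $[0,c]$. Write $N\mapsto|N|$ for its inverse followed by $\Real$. Then $|N|$ is a finite spectrum, and if $N$ has cells in $[0,a]$ there are isomorphisms
\[
 \pi_{i,w}(N\otimes_AA_E)\cong E_{2w+i}|N|\qquad\text{for }a\leq i\leq c.
\]
They are natural in $N$ and $E$, and linear over $\pi_{0,*}A_E=E_{2*}$.
\end{lemma}

\begin{proof}
If $G$ is connective, the fiber of $G\to A\otimes G$ is $(c+1)$-connective. So $[F,G]\to[F,A\otimes G]=[A\otimes F,A\otimes G]_A$ is bijective when $F$ has cells in $[0,c]$. This proves full faithfulness. Applying it to the attaching maps, one skeleton at a time, proves essential surjectivity.

Let $N=A\otimes F$ and consider
\[
 F\otimes A_E\longleftarrow F\otimes\tau_{\geq0}\map(-,E)\longrightarrow\map(-,\Real F\wedge E).
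\]
The left map is an isomorphism on $\pi_{i,*}$ for $i\leq c$. For $F=S(w)$ the right map is a connective cover. By induction over the cells its cofiber has homotopy only in homological degrees at most $a-1$, so it is an isomorphism on $\pi_{i,*}$ for $i\geq a$.
\end{proof}

\begin{lemma}\label{l:strict}
Let $B$ be a cdga in nonnegative degrees which is flat over $\Zp$, and let $N$ be a semifree $B$-module on finitely many generators of positive degree. If $T$ is an $E_\infty$-$B$-algebra with homotopy in homological degrees $[0,c]$, then $E_\infty$-$B$-algebra maps from the cdga $\Sym_BN$ to $T$ are the same as $B$-module maps $N\to T$.
\end{lemma}

\begin{proof}
It suffices to show that the map from the free $E_\infty$-$B$-algebra on $N$ to $\Sym_BN$ has $(c+1)$-connective fiber. Filtering $N$ by its cells reduces this to $B=\Zp$ and $N=\Sigma^k\Zp$ with $k\geq1$. The map is an equivalence on $m$th powers for $m<p$. For $m\geq p$ and $k\geq2$, both $m$th powers are $2p$-connective. For $m\geq p$ and $k=1$ the target is zero, and the homology of the source is a summand of $H_*(QS^1;\Zp)$ lying in degrees at least $p$. This vanishes below degree $2p-2$, since $QS^1$ has no $p$-local homotopy strictly between degrees $1$ and $2p-2$.
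\end{proof}

Here is the result we need from OpenAI. It is the construction behind the main theorem of \cite{OAI:Vn}: see Section 1.2 of that paper for the summary, Section 2 for the algebra structures, and the last section for the Hurewicz images.

\begin{theorem}[\cite{OAI:Vn}]\label{t:openai}
Let $\cU$ be a nonprincipal ultrafilter on the odd primes, and let $\cC=\prod_{\cU}\mathrm{Sp}_{(p)}$. For every $n$ there are maps of commutative algebras $\mathbf{1}=Y_0\to Y_1\to\cdots\to Y_{n+1}$ in $\cC$ and classes $\beta_j:(S^{2p^j-2})_p\to Y_j$, with $\beta_0=(p)_p$, such that:
\begin{enumerate}
\item $Y_j\to Y_{j+1}$ is the cofiber of multiplication by $\beta_j$ in $Y_j$-modules;
\item for $\cU$-almost all $p$, the $BP$-Hurewicz image of $\beta_j$ is a unit multiple of $v_j\cdot1$.
\end{enumerate}
\end{theorem}

The homotopy groups of mapping spectra in an ultraproduct are the ultraproducts of the homotopy groups. In particular the mapping spectra of $\cC$ are rational.

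\section{Some Koszul complex calculations}

\begin{notation}\label{n:R}
Put $\omega_j=2^j-1$, and let $e_j$ be an exterior generator of bidegree $(2\omega_j+1,\,p^j-2^j)$. Let $R_0=\Zp[\sigma]$ with $\sigma$ in bidegree $(2,-1)$, and let $K_1=R_0\langle e_0\rangle$ with $de_0=p$. Suppose we have defined the cdgas $R_{j-1}$ and $K_j=R_{j-1}\langle e_0,\ldots,e_{j-1}\rangle$. As an $R_{j-1}$-module, $K_j$ has cells in $[0,a_j]$, where
\[
 a_j=\sum_{i<j}(2\omega_i+1)=2\omega_j-j.
\]
Let $R_j$ be the symmetric algebra over $R_{j-1}$ on the dual of $K_j$, shifted so that $R_j\otimes_{R_{j-1}}K_j$ contains a tautological cycle
\[
 b_j=\sum_{S\subset\{0,\ldots,j-1\}}r_{j,S}\,e_S
\]
of bidegree $(2\omega_j,\,p^j-2^j)$. Here $e_S$ is the product of the $e_i$, $i\in S$, in increasing order. The new generators $r_{j,S}$ of $R_j$ have homological degree at least $j$. Let $K_{j+1}=(R_j\otimes_{R_{j-1}}K_j)\langle e_j\rangle$ with $de_j=b_j$.

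We write $x_j=r_{j,\emptyset}$, $x_0=p$, $h_{ij}=r_{j,\{i\}}$ and $\wt O_j=\Zp[\sigma,x_1,\ldots,x_j]$. The ordinary Koszul complex, with $de_j=x_j$, is classified by a cdga map $\epsilon:R_j\to\wt O_j$ which kills the $r_{j,S}$ with $S\neq\emptyset$. Finally, $R=R_n$ and $\wt O=\wt O_n$.
\end{notation}

The differential of $R$ is determined by the equations $db_j=0$. The terms of degree $0$ and $1$ in the $e$'s give
\begin{align}
 dx_j&=\sum_{i<j}h_{ij}x_i,\label{eq:dx}\\
 dh_{ij}&=\sum_{i<l<j}h_{lj}h_{il}-\sum_{l<i}r_{j,\{l,i\}}x_l+\sum_{i<l<j}r_{j,\{i,l\}}x_l.\label{eq:dh}
\end{align}

We also write $\sigma$ for $1\in\pi_0S^0=\pi_{2,-1}A$. Then $\pi_{*,*}A_{MU}$ is the quotient of $T=MU_*[\sigma]$ by its elements of homological degree greater than $c$, where $MU_{2w}$ sits in bidegree $(0,w)$.

\begin{definition}
A \emph{tower of length $j$} at $p$ is a commutative square of weight graded $E_\infty$-algebras over $\Zp$,
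\[
\begin{array}{ccc}
 R_j&\xrightarrow{\ \ \epsilon\ \ }&\wt O_j\\
 \big\downarrow&&\big\downarrow\\
 A&\longrightarrow&A_{MU},
\end{array}
\]
in which the left map sends $\sigma$ to $\sigma$ and the right map sends $x_i$ to $\sigma^{\omega_i}v_i$.
\end{definition}

Suppose that $2\omega_j\leq c$. A tower of length $j-1$ then gives a finite spectrum $V_j=|K_j\otimes_{R_{j-1}}A|$ with a unit map $S^0\to V_j$.

\begin{lemma}\label{l:extend}
If $\beta\in\pi_{2p^j-2}V_j$ has $BP$-Hurewicz image $v_j\cdot1$, then the tower extends to one of length $j$ in which $b_j$ maps to $\beta$.
\end{lemma}

\begin{proof}
By Lemmas \ref{l:strict} and \ref{l:lift}, homotopy classes of $R_{j-1}$-algebra maps $R_j\to A_E$ correspond, by taking the image of $b_j$, to elements of
\[
 \pi_{2\omega_j,\,p^j-2^j}(K_j\otimes_{R_{j-1}}A_E)\cong E_{2p^j-2}V_j.
\]
With $E=S^0$, we use $\beta$ to define $R_j\to A$. Lemma \ref{l:strict} also extends $\wt O_{j-1}\to A_{MU}$ to $\wt O_j$, with $x_j\mapsto\sigma^{\omega_j}v_j$. Both composites $R_j\to A_{MU}$ correspond to $v_j\cdot1\in MU_*V_j$, so they are homotopic under $R_{j-1}$.
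\end{proof}

\begin{prop}\label{p:tower}
For every $n$ there is a number $p_0(n)$ such that a tower of length $n$ exists at every prime $p\geq p_0(n)$.
\end{prop}

\begin{proof}
If not, choose a nonprincipal ultrafilter $\cU$ containing the set of primes with no such tower. Consider the ultraproducts of the categories $\cS$ and of the categories of $A$-modules. In each, take the full subcategory of sequences which, after a fixed suspension, have cells in a fixed interval $[0,a]$. Since $c\to\infty$ with $p$, Lemma \ref{l:lift} shows that $A\otimes-$ is a symmetric monoidal equivalence between these subcategories. Its inverse followed by $\Real$ is an exact symmetric monoidal functor to $\cC$.

So if we have towers of length $j-1$ at almost all primes, the sequence $V_j$ is a commutative algebra in $\cC$. Moreover $V_{j-1}\to V_j$ is an algebra map, and it is the cofiber of multiplication by $b_{j-1}$ in $V_{j-1}$-modules. Here $V_0=\mathbf 1$ and $b_0=p$.

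This property determines the algebra. Indeed, let $Y$ be a commutative algebra in $\cC$ and let $\beta:L\to Y$ be a map from a sequence of even spheres. In $\mathrm{Ind}(\cC)$, the free commutative $Y$-algebra with a nullhomotopy of $\beta$ has a filtration with quotients $Y\otimes\Sym^k(\Sigma L)$. These vanish for $k\geq2$, because $\cC$ is rational and a transposition acts by $-1$. So the free algebra is the cofiber of $\beta$ as a module, and it maps by an equivalence to any commutative $Y$-algebra whose unit is such a cofiber.

We now construct towers of length $j-1$ at almost all primes, together with an equivalence of algebras $V_j\simeq Y_j$, where $Y_j$ is as in Theorem \ref{t:openai}. For $j=1$ the tower exists by Lemma \ref{l:strict}, and $V_1\simeq Y_1$ by the previous paragraph. Given this for some $j\leq n$, transport $\beta_j$ to $V_j$ and multiply it by a unit so that its Hurewicz image is $v_j\cdot1$. Lemma \ref{l:extend} extends the towers, and the previous paragraph gives $V_{j+1}\simeq Y_{j+1}$. We end up with towers of length $n$ at $\cU$-almost all primes, which contradicts the choice of $\cU$.
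\end{proof}

From now on we fix a prime $p$ and a tower of length $n$.

\begin{definition}\label{d:conn}
A \emph{connection} is an evenly graded $O$-module $M$ with $\Zp$-linear operators $E_{ij}$ of degree $|v_i|-|v_j|$, for $0\leq i<j\leq n$, such that
\begin{align}
 [E_{ij},v_k]&=\delta_{jk}v_i,\label{eq:leibniz}\\
 [E_{ij},E_{kl}]&=\delta_{jk}E_{il}-\delta_{li}E_{kj},\label{eq:flat}\\
 v_lE_{ij}&=v_iE_{lj}\qquad(l<i<j).\label{eq:syzygy}
\end{align}
A \emph{filtered connection} also has an exhaustive filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ by graded $\Zp$-submodules with
\[
 v_jF_m\subset F_{m+\omega_j},\qquad E_{ij}F_m\subset F_{m+\omega_i-\omega_j}.
\]
Its Rees module is $\wt M=\bigoplus_mF_m$, where an element of $F_m$ of degree $2t$ has bidegree $(2m,t-m)$. This is an $\wt O$-module, with $\sigma$ acting by the inclusions and $x_j$ acting by $v_j:F_m\to F_{m+\omega_j}$.

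We call $M$ \emph{small} if $\wt M$ is finitely generated and $\Tor^{\wt O}(\wt M,\bF_p)$ vanishes in total degrees greater than $2p-6$. The total degree is the sum of the Tor degree and the homological degree.
\end{definition}

\begin{example}\label{e:O}
The ring $O$ is a small filtered connection, with $E_{ij}=v_i\,\partial/\partial v_j$ and with $F_m$ spanned by the monomials satisfying $\sum\alpha_j\omega_j\leq m$. Its Rees module is $\wt O$.
\end{example}

Forgetting differentials, $\wt O$ is a subalgebra of $R$. For a filtered connection $M$ we define $C(M)=R\otimes_{\wt O}\wt M$, with
\[
 d(r\otimes m)=dr\otimes m+(-1)^{|r|}\sum_{i<j}rh_{ij}\otimes E_{ij}m.
\]

\begin{lemma}\label{l:derham}
This makes $C(M)$ a dg $R$-module, and $C(M)\otimes^L_R\wt O\simeq\wt M$ naturally in $M$. If $\wt M$ is finitely generated and $\Tor^{\wt O}(\wt M,\bF_p)$ vanishes above total degree $a$, then $C(M)$ has cells in $[0,a]$.
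\end{lemma}

\begin{proof}
The relations in Definition \ref{d:conn} hold on $\wt M$ with $x_i$ in place of $v_i$. The differential is well defined by \eqref{eq:dx} and \eqref{eq:leibniz}. We have
\[
 d^2(1\otimes m)=\sum dh_{ij}\otimes E_{ij}m-\sum h_{ij}h_{kl}\otimes E_{kl}E_{ij}m.
\]
The $h$'s anticommute, so by \eqref{eq:flat} the second sum is $\sum_{i<l<j}h_{lj}h_{il}\otimes E_{ij}m$. This cancels the contribution of the first term of \eqref{eq:dh}. What remains is
\[
 \sum_{l<i<j}r_{j,\{l,i\}}\otimes(x_iE_{lj}-x_lE_{ij})m,
\]
which is zero by \eqref{eq:syzygy}.

If we ignore differentials, $R$ is free over $\wt O$ and $\epsilon$ is a retraction. So the Tor groups of $C(M)$ and $\wt O$ over the underlying graded algebra of $R$ consist of $\wt M$ in Tor degree zero. The bar construction which computes $C(M)\otimes_R^L\wt O$ is a first quadrant double complex, so it is quasi-isomorphic to $\wt M$.

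Finally, $R$ is the local ring $\Zp$ in homological degree $0$, and $R$ and $C(M)$ are nonnegatively graded and finitely generated over $\Zp$ in each homological degree. Hence $C(M)$ has a minimal semifree resolution, with one cell for each basis element of $H_*(C(M)\otimes_R^L\bF_p)=\Tor^{\wt O}(\wt M,\bF_p)$.
\end{proof}

\begin{remark}
One can think of $R$ as the Chevalley-Eilenberg algebra of the Koszul resolution of the module of vector fields $\bigoplus_jI_j\,\partial/\partial v_j$, in the spirit of \cite{LLS20}. Then $C(M)$ is a de Rham complex, and \eqref{eq:syzygy} says that the connection respects the relations between the vector fields.
\end{remark}

\begin{theorem}\label{t:functor}
The formula $X(M)=|C(M)\otimes_RA|$ defines an additive functor from small filtered connections to the homotopy category of finite spectra. There is a natural isomorphism of $BP_*$-modules
\[
 BP_*X(M)\cong BP_*\otimes_OM,
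\]
compatible with even suspensions. If $M'\to M\to M''$ is short exact on underlying modules, then $X(M')\to X(M)\to X(M'')$ is a cofiber sequence.
\end{theorem}

\begin{proof}
By Lemma \ref{l:derham}, the module $N=C(M)\otimes_RA$ has cells in $[0,c-2]$, so Lemma \ref{l:lift} defines $X(M)$. The tower gives a natural equivalence
\[
 N\otimes_AA_{MU}\simeq\wt M\otimes^L_{\wt O}A_{MU}.
\]
Let $P_\bullet$ be the minimal free resolution of $\wt M$. Its generators have total degree between $0$ and $c-2$. The K\"unneth spectral sequence for the right hand side has $E^1=P_\bullet\otimes_{\wt O}\pi_{*,*}A_{MU}$. Since $T$ is concentrated in even homological degrees, the maps of complexes
\[
 P_\bullet\otimes_{\wt O}\pi_{*,*}A_{MU}\longleftarrow P_\bullet\otimes_{\wt O}T\longrightarrow P_\bullet\otimes_{\wt O}T[\sigma^{-1}]
\]
are isomorphisms in total degrees $c-3$ through $c+1$. So they are isomorphisms on homology in total degrees $c-2$ through $c$.

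We have $\wt M[\sigma^{-1}]=M[\sigma^{\pm1}]$, with $x_j$ acting as $\sigma^{\omega_j}v_j$, and $MU_*$ is flat over $O$. So the homology of the last complex is $(MU_*\otimes_OM)[\sigma^{\pm1}]$, concentrated in Tor degree $0$. Thus $E^2$ is concentrated in Tor degree $0$ in total degrees $c-2$, $c-1$ and $c$, and no later differential enters or leaves total degree $c-2$ or $c-1$. Apply Lemma \ref{l:lift} with $i=c-1$ and $i=c-2$. We find that $MU_*X(M)$ vanishes in odd degrees, and that the edge homomorphism gives a natural isomorphism $MU_*X(M)\cong MU_*\otimes_OM$. Base change to $BP_*$ gives the stated formula. Replacing $M$ by $\Sigma^2M$ only shifts the weights.

For the last statement, the composite $X(M')\to X(M'')$ is null. So we get a map from the cofiber of $X(M')\to X(M)$ to $X(M'')$. It is a $BP_*$-isomorphism of finite spectra, hence an equivalence.
\end{proof}

Note that $X(O)=S^0$, since $C(O)=R$.

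\begin{remark}\label{r:explicit}
For $n\leq4$, a tower of length $n$ exists whenever $p>2^{n+1}$, without Theorem \ref{t:openai}. The calculation just given, applied to $K_j$, shows that $V_j$ is a Smith-Toda complex $V(j-1)$. By Lemma \ref{l:lift} it has a unital multiplication, because $2a_j\leq c$. The class $v_j$ therefore survives the Adams-Novikov spectral sequence for $V_j$, by \cite{To71} for $j\leq3$ and by \cite[Theorem 1.1]{An26} for $j=4$. So Lemma \ref{l:extend} applies at each step.
\end{remark}

\section{Some applications}
We now assume \eqref{eq:range}, with $p_0(n)$ as in Proposition \ref{p:tower}. Put
\[
 a=2(d+1)\omega_n-n+1.
\]
Then $a\leq2^{n+1}(d+1)-4\leq2p-6$.

For a filtered connection $M$, the element $\sigma$ is a nonzerodivisor on $\wt M$. Hence
\[
 \Tor^{\wt O}(\wt M,\bF_p)=\Tor^{O}(\operatorname{gr}M,\bF_p),
\]
where $\operatorname{gr}_mM$ is in homological degree $2m$. For $\operatorname{gr}M=O/I_k$ this is exterior on $e_0,\ldots,e_{k-1}$, with top class in total degree $a_k$.

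\begin{lemma}\label{l:finite}
A filtered connection $M$ of finite length with $F_{(d-1)\omega_n}=M$ is small.
\end{lemma}

\begin{proof}
The composition factors of $\operatorname{gr}M$ are copies of $O/I_{n+1}$ in homological degrees at most $2(d-1)\omega_n$, and $2(d-1)\omega_n+a_{n+1}=a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:primitive}]
We may assume that $M$ is evenly graded. Write $M=BP_*\otimes_O(G/N)$, where $G$ is the free $O$-module on the given primitives. By faithful flatness $N=G\cap(BP_*\otimes_ON)$, and $N\supset I^dG$. We regard $G$ as a sum of shifts of Example \ref{e:O}.

Let $f\in N$. Since $BP_*\otimes_ON$ is a subcomodule, it contains the coefficient of $t_1^{p^{j-1}}$ in $\eta_R(f)$. This coefficient is congruent to $E_{j-1,j}f$ modulo $I^d$. Indeed, monomials in $I^d$ contribute zero to both sides, and Lemma \ref{l:etaR} applies to all other monomials because $d<p$. So $N$ is preserved by the $E_{j-1,j}$, and hence by all the $E_{ij}$.

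With the image filtration, $G/N$ is small by Lemma \ref{l:finite}. The spectrum $X(G)$ is a wedge of spheres, and $X(G)\to X(G/N)$ induces the quotient map $BP_*\otimes_OG\to M$. Hence $BP_*X(G/N)\cong M$ as comodules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:steenrod}]
Let $\cA$ be the Steenrod algebra and $\cP$ the subalgebra of reduced powers. Let $\overline{\cA}=\cA/\!/E(Q_j:j>n)$. Then $H^*V(n)=\overline{\cA}\otimes_{\cP}\bF_p=E(Q_0,\ldots,Q_n)$. For degree reasons $M$ is a module over the Hopf algebra $\overline{\cA}$, so
\[
 H^*V(n)\otimes M\cong\overline{\cA}\otimes_{\cP}M.
\]
The right hand side only depends on $M$ as a $\cP$-module. After splitting and suspending this $\cP$-module, we may assume that it is concentrated in degrees divisible by $q$.

Let $\mathfrak n$ be the graded Lie algebra over $\bF_p$ with basis $E_{ij}$ and bracket \eqref{eq:flat}. Let $U$ be the quotient of its enveloping algebra by the $d$th power of the augmentation ideal. Let $L$ be a finite graded $U$-module in degrees divisible by $q$. With all $v_i$ acting as zero, $L$ is a connection. Filter it by letting $F_m$ be the term number $\lfloor m/\omega_n\rfloor+1$ of its socle series. This is natural in $L$, and the result is small by Lemma \ref{l:finite}. So we have spectra $X(L)$ with $BP_*X(L)=BP_*/I\otimes L$.

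Since $n+1<q$, the spectral sequence
\[
 \Tor^{BP_*}(BP_*X(L),\bF_p)=L\otimes\Lambda(e_0,\ldots,e_n)\Longrightarrow H_*X(L)
\]
collapses for degree reasons. It identifies $L$ with the part of $H_*X(L)$ in degrees divisible by $q$. Thus $\cP$ acts on $L$ on the right, naturally in $L$ and compatibly with suspension. Such an action is given by a map of graded algebras $\theta:\cP^{op}\to U$.

We claim that $\theta$ is onto. We may assume that $d\geq2$. For $1\leq j\leq n$, let $L_j$ be the subquotient of $O/I^2$ with basis $v_{j-1},v_j$. With the filtration coming from $O$, naturality shows that $BP_*X(L_j)$ is the corresponding subquotient of the comodule $BP_*/I^2$. The same holds for the socle filtration, since both filtrations map to their sum, which is small by Lemma \ref{l:finite}. By Lemma \ref{l:etaR}, $P^{p^{j-1}}$ therefore sends $v_j$ to $\pm v_{j-1}$. Decomposable elements of $U$ act trivially on $L_j$, and the generators of $U$ have distinct degrees. So $\theta(P^{p^{j-1}})\equiv\pm E_{j-1,j}$ modulo decomposables, which proves the claim.

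Let $\mathfrak m$ be the augmentation ideal of $\cP$. By a theorem of May \cite{Ma64}, the associated graded of the $\mathfrak m$-adic filtration has a basis of ordered monomials, with exponents less than $p$, in the Milnor elements $P^s_t$. Here $P^s_t$ has filtration $t$ and degree $2p^s(p^t-1)$. Below degree $2(p-1)p^n$ only those with $s+t\leq n$ occur. Matching $P^s_t$ with $E_{s,s+t}$ and using $d<p$, we see that $\cP/\mathfrak m^d$ and $U$ have the same dimension in each of these degrees. So in this range $\theta$ induces an isomorphism $(\cP/\mathfrak m^d)^{op}\to U$.

It follows that the dual of $M$ is the restriction along $\theta$ of a $U$-module $L$. Put $X=X(L)$, so that $M$ is the part of $H^*X$ in degrees divisible by $q$. A composition series for $L$ builds $X$ from suspensions of $X(\bF_p)=V(n)$. As $\dim H^*X=2^{n+1}\dim L$, the resulting cofiber sequences are short exact in cohomology. Hence $H^*X=E(Q_0,\ldots,Q_n)\otimes M$. For $j>n$, a class in $Q_jM$ has degree congruent to $1$ modulo $q$, so it lies in $\sum_{i\leq n}Q_iM$. It must be zero, because $|Q_j|-|Q_i|\geq2(p-1)p^n$. Therefore $H^*X\cong\overline{\cA}\otimes_{\cP}M$.
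\end{proof}

It remains to treat ideals. Recall that an ideal generated by monomials is \emph{strongly stable} if it contains $uv_{j-1}$ whenever it contains a monomial $uv_j$ with $j\geq1$.

\begin{lemma}\label{l:stable}
An ideal $J$ as in Theorem \ref{t:main} is generated by monomials of degree at most $d$ in $v_1,\ldots,v_n$. It is invariant if and only if it is strongly stable, and this happens if and only if it is a sum of products of $I_1,\ldots,I_{n+1}$.
\end{lemma}

\begin{proof}
Suppose $\sum_{j\geq1}\alpha_j(p^j-1)=\sum_{j\geq1}\alpha'_j(p^j-1)$, where $\sum\alpha_j$ and $\sum\alpha'_j$ are less than $p$. Reducing mod $p$ gives $\sum\alpha_j=\sum\alpha'_j$, and then $\alpha=\alpha'$ by uniqueness of base $p$ expansions. So every homogeneous component of a generator of $J$ is zero or a unit multiple of a monomial.

Thus $J$ is a direct sum of subgroups of the groups $\Zp\cdot v_1^{\alpha_1}v_2^{\alpha_2}\cdots$. Suppose $J$ is invariant and $uv_j$ is one of its monomial generators, with $k$ factors in all. By Lemma \ref{l:etaR}, $J$ contains an element congruent to a unit multiple of $uv_{j-1}$ modulo $I^{k+1}$. Projecting to the appropriate summand shows that $uv_{j-1}\in J$. So $J$ is strongly stable.

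The smallest strongly stable ideal containing $v_{j_1}\cdots v_{j_k}$ is $I_{j_1+1}\cdots I_{j_k+1}$, so a strongly stable ideal is a sum of such products. Finally, sums and products of invariant ideals are invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $BP_*X\cong BP_*/J$, then the generator lies in the lowest degree. So it is primitive, and its annihilator $J$ is invariant. Conditions (2) and (3) are equivalent by Lemma \ref{l:stable}.

Now suppose that $J$ is invariant, and regard it as a strongly stable ideal of $O$. It is preserved by the $E_{ij}$, so $O/J$ is a filtered connection. Strongly stable ideals have linear quotients \cite{EK90,HT02}. This means that the minimal monomial generators can be ordered as $u_1,u_2,\ldots$ so that
\[
 (u_1,\ldots,u_{k-1}):u_k=(v_0,\ldots,v_{m-1})=I_m,
\]
where $m\leq n$ is the largest index occurring in $u_k$. This is a statement about divisibility of monomials, so it is not affected by setting $v_0=p$.

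Hence $J$ has a finite filtration whose quotients are copies of $O/I_m$, $m\leq n$, generated in homological degrees at most $2d\omega_n$. So $\Tor^O(O/J,\bF_p)$ vanishes above total degree $2d\omega_n+a_n+1=a$, and $O/J$ is small. By Theorem \ref{t:functor}, the finite spectrum $X=X(O/J)$ has $BP_*X\cong BP_*/J$. This is an isomorphism of comodules, since $S^0=X(O)\to X$ induces the quotient map.

Finally, $C(O/J)$ is a quotient cdga of $R$. So $N=C(O/J)\otimes_RA$ is a commutative $A$-algebra with cells in $[0,a]$. Write $N=A\otimes F$. If $p>3\cdot2^n(d+1)$ then $3a\leq c$, so Lemma \ref{l:lift} applies to $F$, $F\otimes F$ and $F\otimes F\otimes F$. The unit and multiplication of $N$ therefore lift to $F$, and satisfy the unit, associativity and commutativity laws up to homotopy. Applying $\Real$ gives the ring structure on $X$.
\end{proof}

\end{document}
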